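\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\widetilde M}
\newcommand{\orb}{\mathcal O}
\newcommand{\eps}{\varepsilon}

\title{Positive entropy in smoothly trivial contact mapping classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a contact isotopy class can force positive topological entropy even when its smooth isotopy class is trivial. This happens for the contact structure of every skew Anosov flow with orientable foliations on a closed hyperbolic $3$-manifold. We construct a contactomorphism that shifts the strings of freely homotopic periodic orbits, and we prove that no transverse isotopy can undo the exponential growth of lengths along a string. We also answer a question of Barthelm\'e: if one of the two contact structures supporting an Anosov flow admits an Anosov Reeb flow, then the two flows are orbit equivalent.
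\end{abstract}

\maketitle

\section{Introduction}

An old problem in dynamics is to determine how much complexity an isotopy class imposes on its members. On a surface, every map in a pseudo-Anosov class has positive topological entropy. On a closed hyperbolic $3$-manifold nothing of the kind happens, since every diffeomorphism is isotopic to an isometry. Contactomorphisms carry the finer relation of contact isotopy, and one can ask whether it imposes dynamics of its own.

\begin{question}\label{q1}
Is there a contactomorphism $f$ of a closed contact manifold, smoothly isotopic to the identity, such that every contactomorphism contact isotopic to $f$ has positive topological entropy?
\end{question}

We do not know a printed formulation of this question. It is the dynamical form of the problem of exotic contactomorphisms. Smoothly trivial contact mapping classes of finite order were found on circle bundles by Giroux and Massot \cite{GM}. Classes of infinite order were found on $S^1\times S^2$ by Gompf and by Ding and Geiges \cite{DG}, and in higher dimensions by Gironella \cite{Gir}. Fern\'andez and Mu\~noz-Ech\'aniz \cite{FM} obtained formally trivial classes of infinite order on connected sums. None of these works bounds entropy from below. The known entropy bounds in contact topology concern Reeb flows and positive contactomorphisms \cite{Al,Da}, which are contact isotopic to the identity, so those bounds do not hold on a whole isotopy class. A symplectic counterpart, with polynomial growth, is in \cite{FS}.

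The main goal of this article is to answer Question~\ref{q1} positively. We use an idea of Barthelm\'e and Fenley \cite{BF}. The free homotopy class of a periodic orbit of a skew Anosov flow is a \emph{string} $(\alpha_j)_{j\in\Z}$. Coherent lifts of its members separate linearly in $j$, so on a hyperbolic manifold their lengths grow exponentially. They use this to count conjugacy classes. A smooth isotopy can shorten the $\alpha_j$ at will. We show that the contact structure of the flow remembers both the string and its lengths.

The presence of strings also settles a question of Barthelm\'e, recorded by Bowden and Massoni \cite[Question 5]{BoM}. Recall that an Anosov flow with orientable foliations is tangent to a pair of contact structures of opposite signs, its \emph{bi-contact structure}.

\begin{question}[Barthelm\'e]\label{q2}
Suppose that one of these two contact structures admits an Anosov Reeb flow. Must the original flow be $\R$-covered?
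\end{question}

\subsection{Statement of results}

Flows, contactomorphisms and knots are smooth. Let $\phi$ be a skew $\R$-covered Anosov flow with orientable foliations on a closed $3$-manifold $M$. Its \emph{contact structure} $\xi$ is the member of its bi-contact structure specified in Section~\ref{ss:contact}. By \cite{BoM}, these are, up to isotopy, exactly the contact structures having an Anosov Reeb flow with orientable foliations. Many hyperbolic manifolds carry such flows \cite{Fe94,FH}.

A contactomorphism is \emph{formally trivial} if it is the endpoint of a smooth isotopy $(f_s)$ from the identity such that the loop $(f_s)_*\xi$ is contractible among plane fields. In Section~\ref{s:loop} we construct a formally trivial contactomorphism $f$ of $(M,\xi)$.

\begin{thmintro}\label{t:entropy}
If $M$ is hyperbolic, there is $\delta_0>0$ such that every contactomorphism $F$ contact isotopic to $f^n$, $n\in\Z$, satisfies
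\[ h_{\rm top}(F)\ \geq\ \delta_0|n|. \]
\end{thmintro}

This comes from a length estimate that holds on any $M$. We fix a Riemannian metric and write $l(\alpha)$ for the period of an orbit.

\begin{thmintro}\label{t:length}
There is $C>0$ with the following property. For every string $(\alpha_j)$ there is a transverse knot $K$ such that, for all $n\in\Z$, every knot transversely isotopic to $f^n(K)$ has length at least $l(\alpha_{2n})/C-C$.
\end{thmintro}

\begin{corintro}\label{c:order}
If $M$ is not Seifert fibered, the contact mapping class of $f$ has infinite order. If $M$ is hyperbolic, it is undistorted in every finitely generated group of contact mapping classes containing it.
\end{corintro}

We do not determine the optimal $\delta_0$, nor the whole contact mapping class group. Our last result answers Question~\ref{q2}. Two flows are \emph{isotopically equivalent} if a homeomorphism isotopic to the identity maps the unoriented orbits of one to those of the other.

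\begin{thmintro}\label{t:reeb}
Let $\psi$ be an Anosov flow with orientable foliations on a closed $3$-manifold. Suppose that one member of its bi-contact structure admits an Anosov Reeb flow $\phi$ with orientable foliations. Then $\psi$ is isotopically equivalent to $\phi$. In particular $\psi$ is skew.
\end{thmintro}

If the foliations of $\phi$ are not orientable, passing to a finite cover shows that $\psi$ is still $\R$-covered. No transitivity assumption is made on $\psi$.

Several ingredients come from elsewhere. Bowden and Massoni \cite{BoM} showed that orbit equivalences can be replaced by contactomorphisms in the same smooth isotopy class. We give a different construction, because we need to follow the action on knots. It combines Thurston's space of triples \cite{Th} with the linear perturbations of foliations of \cite{ET,Mi}. The model for Theorem~\ref{t:length} is the rigidity of linear curves in $T^3$ and in circle bundles \cite{Gh,GM}. Fronts in the orbit space and cyclic covers are used by Bowden and Colin \cite{BC}, who show that the \emph{two} contact structures together determine an Anosov flow on a hyperbolic manifold. The first half of the proof of Theorem~\ref{t:reeb} follows \cite{BM} and Barthelm\'e's study of Reeb flows transverse to both weak foliations (reference [B25] of \cite{BoM}).

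\subsection{Structure of the paper}

Section~\ref{s:back} contains the background. In Section~\ref{s:loop} we construct $f$ and show that it shifts strings. In Section~\ref{s:walls} we find walls that transverse knots cannot avoid. Counting these walls gives Theorems~\ref{t:entropy} and~\ref{t:length} and Corollary~\ref{c:order} in Section~\ref{s:cons}. Theorem~\ref{t:reeb} is proved in Section~\ref{s:reeb}.

\section{Background and preliminary results}\label{s:back}

\subsection{Generalities on skew flows}

Let $X$ generate $\phi$, let $\Gamma=\pi_1(M)$, and let $\pi\colon\M\to\orb$ be the projection to the orbit space, a smooth plane. We use the following facts \cite{Ba95,Fe94}.

The stable and unstable leaf spaces can be identified equivariantly with one line $\Lambda$. The group $\Gamma$ acts on $\Lambda$ by increasing homeomorphisms, which commute with a homeomorphism $\tau>\mathrm{id}$. If $x$ and $y$ denote the stable and unstable leaf of a point, then
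\[ \orb=\{(x,y)\in\Lambda^2 \mid x<y<\tau x\}. \]
The flow is transitive, so lifts of periodic orbits are dense in $\orb$. As for any Anosov flow, an element of $\Gamma$ that fixes a leaf fixes a point of that leaf in $\orb$.

The weak foliations have $C^1$ tangent planes \cite{Ha}. Thus $\Lambda$ has two $C^1$ structures, one making $x$ a submersion and the other making $y$ a submersion. They need not agree, and $\tau$ need not be differentiable.

\subsection{Strings of orbits}\label{ss:strings}

Let $(a_0,a_1)\in\orb$ be a lift of a periodic orbit, and set $a_{j+2}=\tau a_j$. The point $\tilde\alpha_j=(a_j,a_{j+1})$ projects to a periodic orbit $\alpha_j$, and $(\alpha_j)$ is the \emph{string} of $\alpha_0$. The $\tilde\alpha_j$ have a common infinite cyclic stabilizer $\langle g\rangle$. The orbits $\alpha_j$ represent $g$ and $g^{-1}$ alternately.

The fixed points of $g$ on $\Lambda$ are exactly the $a_j$. We choose $g$ so that it moves $I_j=(a_j,a_{j+1})$ upward for even $j$ and downward for odd $j$. The set $L_j=I_j\times I_{j+1}$ is the lozenge with corners $\tilde\alpha_j$ and $\tilde\alpha_{j+1}$.

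\begin{proposition}[Barthelm\'e--Fenley \cite{BF}]\label{p:BF}
\begin{enumerate}
\item If $M$ is not Seifert fibered, some string consists of pairwise distinct orbits.
\item If $M$ is hyperbolic, there is $\delta_0>0$ such that every string satisfies $l(\alpha_{2n})\geq Be^{\delta_0|n|}$ for some $B>0$ and all $n\in\Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \cite[Theorem 2]{BF}, if $M$ is not Seifert fibered then some string contains infinitely many orbits. A coincidence $\alpha_i=\alpha_j$ with $i\neq j$ would make that string periodic. This gives (1).

Part (2) is contained in \cite[Theorem 5]{BF}, and we recall the argument. By local product structure, there is $\delta_0>0$ such that two stable leaves at distance less than $\delta_0$ in $\M=\mathbb H^3$ meet a common unstable leaf. No unstable leaf meets both $a_j$ and $a_{j+2}$. As stable leaves separate $\M$, we get $d(\tilde\alpha_0,\tilde\alpha_{2n})\geq\delta_0|n|$. So $\tilde\alpha_{2n}$ stays at distance at least $\delta_0|n|-O(1)$ from the axis of $g$. At distance $d$, the projection to the axis divides lengths by at least $\cosh d$.
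\end{proof}

\subsection{The contact structure}\label{ss:contact}

\begin{lemma}\label{l:avg}
Let $V$ be a $C^1$ vector field on $M$ with flow $V^t$, and let $r$ be a continuous function. Suppose that for every $P$ there is $T>0$ with $\int_0^Tr(V^tP)\,dt>0$. Then $r+Vw>0$ for some smooth function $w$.
\end{lemma}

\begin{proof}
By compactness we can take $T$ bounded and the integrals bounded away from $0$. Concatenating, we find one large $T$ that works for all $P$. The same $T$ works for a smooth function $\hat r$ close to $r$. The $C^1$ function $w_0=\frac1T\int_0^T(T-t)\,\hat r\circ V^t\,dt$ satisfies $\hat r+Vw_0=\frac1T\int_0^T\hat r\circ V^t\,dt$. Take $w$ smooth and $C^1$-close to $w_0$.
\end{proof}

For $C^1$ one-forms, write $\langle\omega,\omega'\rangle=\omega\wedge d\omega'+\omega'\wedge d\omega$. Then $\langle\lambda\omega,\lambda\omega'\rangle=\lambda^2\langle\omega,\omega'\rangle$ for any $C^1$ function $\lambda$. Suppose that $\omega,\omega'$ are nonsingular and integrable, and that both vanish on $V$. Then $i_Vd\omega=r\omega$ and $i_Vd\omega'=r'\omega'$ for continuous \emph{rates} $r,r'$, and
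\begin{equation}\label{e:pair}
i_V\langle\omega,\omega'\rangle=(r-r')\,\omega\wedge\omega'.
\end{equation}
Multiplying $\omega$ by $e^w$ adds $Vw$ to its rate.

For an Anosov flow with orientable foliations, let $\omega_x,\omega_y$ be $C^1$ forms defining the stable and unstable foliations. By Lemma~\ref{l:avg}, we may assume that their rates along $X$ satisfy $r_x>0>r_y$. By \eqref{e:pair}, the forms $\omega_x\mp\omega_y$ are contact, of opposite signs. Their kernels are the bi-contact structure \cite{Mi,ET}, well defined up to isotopy.

For our skew flow, we choose signs so that $\omega_x=D_x\,dx$ and $\omega_y=D_y\,dy$ on $\M$ with $D_x,D_y>0$. We set
\[ \xi=\ker(\omega_x-\omega_y). \]
We may assume that $\omega_x-\omega_y$ is smooth: approximate it in the $C^1$ topology by a smooth form vanishing on $X$, and decompose that form along the two foliations.

Along an orbit, $D_x$ increases and $D_y$ decreases, and $D_y\to\infty$ in backward time. The plane $\xi_P$ projects to a line at $\pi(P)$ of slope $dy/dx=D_x/D_y$. This slope is positive and strictly increasing along the orbit.

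\section{A loop of contact structures}\label{s:loop}

\subsection{A third foliation}

Choose a smooth vector field $e$ such that $\omega_y(e)$ is $C^1$-close to $-1$. Let $h$ be its time-$\eps$ map, for a small $\eps>0$, and denote by $h$ also the time-$\eps$ map on $\M$. Set
\[ \omega_z=h^*\omega_y,\qquad z=y\circ h. \]
We have $(\mathcal L_e\omega_y)(X)=X(\omega_y(e))-r_y\,\omega_y(e)<0$. Hence $\omega_z(X)<0$ for small $\eps$, and $\omega_x,\omega_y,\omega_z$ form a coframe. We orient $M$ by $\Omega=\omega_x\wedge\omega_y\wedge\omega_z$.

\begin{lemma}\label{l:triple}
The map $(x,z,y)$ is an equivariant homeomorphism from $\M$ to
\[ \Theta=\{(x,z,y)\in\Lambda^3\mid x<z<y<\tau x\}. \]
Along each orbit, $z$ decreases from $y$ to $x$.
\end{lemma}

\begin{proof}
Since $\omega_z(X)<0$, the function $z$ strictly decreases along orbits. The unstable leaf of $h(P)$ meets the strong stable leaf of $P$ at a point $P^\flat$. This point is on the side where $y$ decreases, at a distance from $P$ comparable to $\eps$. We have $z(\phi^tP)=y(Q_t)$, where $Q_t=\phi^{-t}((\phi^tP)^\flat)$ lies on a fixed strong stable half-leaf of $P$. The point $Q_t$ tends to $P$ as $t\to-\infty$, and to infinity as $t\to+\infty$. The function $y$ maps this half-leaf onto $(x(P),y(P))$. So the map is a continuous bijection onto $\Theta$, and invariance of domain concludes.
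\end{proof}

We identify $\M$ with $\Theta$. In particular $\Gamma$ acts properly discontinuously and cocompactly on $\Theta$. The functions $x,z,y$ are $C^1$ coordinates, when each is given the appropriate structure on $\Lambda$.

\begin{lemma}\label{l:three}
For small $\eps$ there is a smooth function $w$ such that
\[ \langle\omega_x,-\omega_y\rangle>0,\qquad\langle\omega_x,-\omega_z\rangle>0,\qquad\langle\omega_y,-e^w\omega_z\rangle>0. \]
\end{lemma}

\begin{proof}
By \eqref{e:pair}, $\langle\omega_x,-\omega_y\rangle=\frac{r_y-r_x}{\omega_z(X)}\,\Omega>0$. The second inequality follows because $\omega_z\to\omega_y$ in the $C^1$ topology as $\eps\to0$.

For the third, define $V$ by $\omega_x(V)=1$ and $\omega_y(V)=\omega_z(V)=0$. Let $\rho_y,\rho_z$ be the rates of $\omega_y,\omega_z$ along $V$. By \eqref{e:pair},
\[ \langle\omega_y,-e^w\omega_z\rangle=e^w(\rho_z-\rho_y+Vw)\,\Omega. \]
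Write $\omega_z=D_z\,dz$, so that $D_z=D_y\circ h$. The integral of $\rho_z-\rho_y$ along an orbit of $V$ is the variation of $\log(D_z/D_y)$. On such an orbit $z$ and $y$ are fixed, and $x$ increases to $z$. By Lemma~\ref{l:avg}, it suffices to prove that $D_z/D_y\to\infty$ as $x\uparrow z$.

Fix $z_0\in(z,y)$. Since $D_y$ is an increasing function of the middle coordinate,
\[ D_y(x,z,y)\leq D_y(x,z_0,y)\longrightarrow D_y(z,z_0,y). \]
So $D_y$ stays bounded.

Now consider the equivariant homeomorphism $\varsigma(x,z,y)=(\tau^{-1}y,x,z)$ of $\Theta$. Under $\gamma\in\Gamma$, both $D_z$ and $D_y\circ\varsigma$ are divided by $\gamma'(z)$. Their ratio is therefore a positive continuous function on $M$, and is bounded away from $0$. As $x\uparrow z$, the point $\varsigma(x,z,y)$ runs backward to infinity along the fixed orbit $(\tau^{-1}y,z)$ of $\phi$. Hence $D_y\circ\varsigma\to\infty$, and so $D_z\to\infty$.
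\end{proof}

\subsection{The contactomorphism}

Put
\[ (x_0,x_1,x_2)=(x,z,y),\quad x_{j+3}=\tau x_j,\qquad(\nu_0,\nu_1,\nu_2)=(\omega_x,-\omega_z,\omega_y),\quad\nu_{j+3}=-\nu_j. \]
Thus $x_j<x_{j+1}$ for all $j$, and $\nu_j$ is positive in the directions where $(-1)^jx_j$ increases. Lemma~\ref{l:three} gives a $3$-periodic sequence of smooth functions $\lambda_j>0$, with $\lambda_{-1}=1$, such that $\langle\nu_j,\lambda_j\nu_{j+1}\rangle>0$. For small $\delta>0$, consider the two paths
\begin{align*}
\text{edge }j:&\quad\nu_j+s\lambda_j\nu_{j+1}, &&\delta\leq s\leq\delta^{-1},\\
\text{vertex }j:&\quad\nu_j+\delta\big((1-s)\lambda_{j-1}^{-1}\nu_{j-1}+s\lambda_j\nu_{j+1}\big), &&0\leq s\leq1.
\end{align*}
All these forms are positive contact forms. On an edge this is because each $\nu_j$ is integrable. At a vertex, the form $\theta=\nu_j+\delta\mu$ has $\theta\wedge d\theta=\delta\langle\nu_j,\mu\rangle+O(\delta^2)$, with $\langle\nu_j,\mu\rangle>0$.

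Up to positive factors, vertex $j$ joins the end of edge $j-1$ to the start of edge $j$. At $s=1$, edges $-1$ and $5$ both equal $\omega_x-\omega_y$. Going from one to the other gives a loop of $C^1$ contact structures based at $\xi$.

Approximate this loop, in the $C^1$ topology, by a smooth loop $(\xi_s)$ based at $\xi$. Gray's theorem gives an isotopy $(f_s)$ with $(f_s)_*\xi=\xi_s$. We define $f=f_1$. Lifting the isotopy gives a lift $\tilde f$ that commutes with $\Gamma$. Any two good approximations are homotopic through loops of contact structures, by linear interpolation. So $f$ and $\tilde f$ are well defined up to equivariant contact isotopy.

The contactomorphism $f$ is formally trivial. Indeed, deforming the $\lambda_j$ to $1$ turns our loop into a loop of forms with constant coefficients in the coframe, and $\R^3\smallsetminus\{0\}$ is simply connected.

\subsection{The action on strings}

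Fix a string, with the notation of Section~\ref{ss:strings}. A \emph{$g$-line} is a $C^1$ embedding $c\colon\R\to\M$ with $c(t+1)=g\,c(t)$. Two $g$-lines transverse to $\xi$ are \emph{isotopic} if they are joined by a path of such lines. For even $m$, let $\mathcal T_m$ be the set of $g$-lines that project into $L_m$ and satisfy $\omega_x(c')>0>\omega_y(c')$. They are transverse to $\xi$.

\begin{proposition}\label{p:shift}
The lines of $\mathcal T_m$ are all isotopic, and $\tilde f$ maps their isotopy class to that of $\mathcal T_{m+2}$.
\end{proposition}

\begin{proof}
Let $\mathcal C_j$ be the set of $g$-lines along which
\[ x_j\in I_{m+j},\qquad x_{j+1}\in I_{m+j+1},\qquad\nu_j(c')>0,\qquad\nu_{j+1}(c')>0. \]
These signs agree with the directions in which $g$ moves the two intervals. Since $x_{-1}=\tau^{-1}y$, $x_5=\tau y$ and $x_6=\tau^2x$, we have $\mathcal C_{-1}=\mathcal T_m$ and $\mathcal C_5=\mathcal T_{m+2}$.

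Each $\mathcal C_j$ is path connected. Indeed, each of the coordinates $x_j,x_{j+1}$ of such a line is a lift of a circle diffeomorphism with prescribed orientation, and these lifts form a path connected set. The remaining coordinate is a section of a bundle with fiber $\R$. Injectivity is automatic, since $x_j$ is strictly monotone.

Next, $\mathcal C_{j-1}\cap\mathcal C_j\neq\emptyset$. Choose equivariant monotone paths $x_i(t)\in I_{m+i}$ for $i=j-1,j,j+1$, with nonzero derivatives. They define a $g$-line provided that $x_{j+1}(t)<\tau x_{j-1}(t)$ for all $t$. Both sides lie in $I_{m+j+1}$, so this is achieved by translating the parameter of one path by a large integer.

Lines in $\mathcal C_j$ are positively transverse to all the forms of edge $j$. Lines in $\mathcal C_{j-1}\cap\mathcal C_j$ are positively transverse to all the forms of vertex $j$. We thus get a path $(c_s)$ from $\mathcal T_m$ to $\mathcal T_{m+2}$, with $c_s$ transverse to the contact structure at time $s$ of the loop. This remains true for a good enough smooth approximation $(\xi_s)$, and we are free to choose that approximation depending on $m$. Then $\tilde f_s^{-1}\circ c_s$ is an isotopy from $c_0$ to $\tilde f^{-1}\circ c_1$.
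\end{proof}

\section{Walls that transverse knots cannot avoid}\label{s:walls}

\subsection{A model}

We work in $\R^3$ with the contact form $dv-p\,du$. Let $\kappa(u)=\cos u+(\sin u)/u$, so that $\kappa(0)=2$ and $\kappa(\pm\pi)=-1$.

\begin{lemma}\label{l:model}
Let $T$ be obtained from the line $\{u=p=0\}$ by a compactly supported isotopy through embedded transverse lines. Let $k(u,v)$ be a smooth function with compact support in $\{0<|u|<\pi\}$. Then $T$ meets
\[ \Sigma_k=\{\,|u|\leq\pi,\ \ v\kappa(u)+k(u,v)=p\sin u\,\}. \]
\end{lemma}

\begin{proof}
Use the coordinates $(A,B,u)$ given by
\[ v=A\cos u+B\sin u,\qquad p=-A\sin u+B\kappa(u). \]
The determinant is $1+(\sin u\cos u)/u>0$. The initial line becomes $\{u=B=0\}$, and $\Sigma_0=\{A=0,\ |u|\leq\pi\}$. The contact form becomes the member $\theta_0$ of the family
\[ \theta_\eps=\cos\rho\;dA+\frac{\sin\rho}{\rho}\,(u\,dB-B\,du),\qquad\rho=\sqrt{u^2+\eps^2B^2}. \]
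For $\eps>0$, write $u=\rho\cos\vartheta$ and $\eps B=\rho\sin\vartheta$. Then $\theta_\eps=\cos\rho\,dA+\eps^{-1}\rho\sin\rho\,d\vartheta$ is the standard overtwisted form, and $\Delta_\eps=\{A=0,\ \rho\leq\pi\}$ is an overtwisted disk.

The complement of the axis $\{\rho=0\}$ is tight. Indeed, on its universal cover $\theta_\eps$ is a positive multiple of $\cos\Phi\,dA+\sin\Phi\,d\vartheta$, with $\Phi'(\rho)>0$. This is an open subset of the standard contact $\R^3$, which is tight by Bennequin's theorem.

As $\eps\to0$, $\theta_\eps$ converges to $\theta_0$ uniformly on compact sets, and the axis is transverse to every $\ker\theta_\eps$. So for small $\eps$ the given isotopy is also transverse to $\ker\theta_\eps$. By the contact isotopy extension theorem \cite[\S2.6]{Ge}, the complement of $T$ is tight for $\theta_\eps$.

The diffeomorphism $\Psi(u,v,p)=(u,v,p+k/\sin u)$ maps $\Sigma_0$ to $\Sigma_k$. The points of $\Sigma_0$ that it moves lie in a compact subset of $\Sigma_0\cap\{|u|<\pi\}$. For small $\eps$ this subset is in the interior of $\Delta_\eps$. Then $\Psi(\Delta_\eps)\subset\Sigma_k$ is an overtwisted disk, so it meets $T$.
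\end{proof}

\subsection{Walls in the space of triples}

Given $q=(q_0,q_1)\in\orb$, set $q_{j+2}=\tau q_j$ and $J_j=(q_j,q_{j+1})$. Let $E_0(q)$ be the set of triples in $\Theta$ with at least two coordinates in $\bigcup_{j\text{ even}}\overline{J_j}$. Define $E_1(q)$ in the same way with odd $j$. These two closed sets cover $\Theta$. The \emph{wall} of $q$ is
\[ W(q)=E_0(q)\cap E_1(q)\cap\{q_{-2}\leq x\leq q_2\}. \]
Clearly $W(\gamma q)=\gamma W(q)$ for $\gamma\in\Gamma$.

\begin{lemma}\label{l:compact}
If $Z\subset\Theta$ is compact, then $\{q\mid W(q)\cap Z\neq\emptyset\}$ is relatively compact in $\orb$.
\end{lemma}

\begin{proof}
The condition on $x$ keeps $q_0$ and $q_1$ bounded. If a sequence of such $q$ leaves every compact set, then along a subsequence the intervals $J_j$ of one parity shrink to the points of a single $\tau$-orbit. In the limit, some triple of $Z$ has two coordinates in that orbit. This is impossible in $\Theta$.
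\end{proof}

\begin{proposition}\label{p:wall}
Let $c$ be a smooth transverse $g$-line isotopic to the lines of $\mathcal T_m$. Then $c$ meets $W(q)$ for every $q\in L_m$.
\end{proposition}

\begin{proof}
Suppose that $c$ misses $W(q)$. Choose a smooth isotopy $(c_s)$ with $c_1=c$, where $c_0\in\mathcal T_m$ and $\pi\circ c_0$ passes through $q$. Write $\pi\circ c_0(t)=(x(t),y(t))$.

\smallskip\noindent
\textbf{First step: cutting off the isotopy.}
The points $g^iq$ leave every compact subset of $\orb$ as $|i|\to\infty$. By Lemma~\ref{l:compact}, there is $N$ such that $c_s(t)\notin W(q)$ for all $s$ and all $|t|\geq N$. Let $\chi\colon\R\to[0,1]$ have compact support, be equal to $1$ on $[-N,N]$, and have very small derivative. Set $\hat c_s(t)=c_{s\chi(t)}(t)$.

On each parameter interval of bounded length, $\hat c_s$ is $C^1$-close to one of the $c_{s'}$, and these form a compact family modulo $g$. Points with distant parameters are distant. Hence the $\hat c_s$ are embedded and transverse. They agree with $c_0$ outside a compact parameter interval $I$, and $\hat c_1$ misses $W(q)$.

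Let $Z=\bigcup_s\hat c_s(I)$. Choose $N'$ so large that $I\subset(-N',N')$ and that the two regions
\begin{equation}\label{e:regions}
\{x\leq x(-N'),\ y\geq y(-N')\},\qquad\{x\geq x(N'),\ y\leq y(N')\}
\end{equation}
of $\orb$ miss $\pi(Z)$. This is possible because they shrink to the boundary points $(a_m,a_{m+2})$ and $(a_{m+1},a_{m+1})$.

\smallskip\noindent
\textbf{Second step: passing to the model.}
Choose an increasing $C^1$ coordinate $H$ on the stable leaf space with $H(q_j)=j\pi/2$ for $j=-1,0,1$. Since $I_m\subset(q_{-1},q_1)$ and $I_{m+1}\subset(q_0,q_2)$, we can choose an increasing $C^1$ coordinate $G$ on the unstable leaf space such that $G(q_{j+1})=j\pi/2$ for $j=-1,0,1$, and $G(y(t))=-H(x(t))$ for $|t|\leq N'+1$.

Approximate $(H(x)+G(y),\,G(y)-H(x))$, in the fine $C^1$ topology, by a smooth embedding $(u,v)\colon\orb\to\R^2$. We can do so keeping the following properties:
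\begin{enumerate}
\item[(a)] $(q_j,q_{j+1})$ has coordinates $(j\pi,0)$ for $j=-1,0,1$;
\item[(b)] $u=0$ along $\pi\circ c_0([-N'-1,N'+1])$;
\item[(c)] $du>0$ on nonzero vectors with $dx,dy\geq0$, and $dv>0$ on nonzero vectors with $dx\leq0\leq dy$.
\end{enumerate}
By (c), $u$ is strictly increasing for the product order on $\orb$. So two distinct points with the same $u$ are not comparable, and the one with smaller $x$ and larger $y$ has larger $v$.

Let $p(P)$ be the slope $dv/du$ of the projection of $\xi_P$. It increases with the slope $dy/dx$, so on each orbit it is a strictly decreasing function of $z$. Thus $(u,v,p)$ is a contact embedding of $\M$ in the model.

Extend the arcs $\hat c_s([-N',N'])$ by two fixed rays in the plane $\{u=0\}$. We take these rays to be graphs over the $v$-axis, with $p=0$ for large $|v|$. They are transverse. They miss $Z$, since any point of $\orb$ under them is in one of the regions \eqref{e:regions}. We obtain a compactly supported isotopy of embedded transverse lines. At $s=0$ the line is a graph over the $v$-axis in $\{u=0\}$, so it is isotopic to $\{u=p=0\}$. Hence the line $T$ obtained at $s=1$ satisfies the hypothesis of Lemma~\ref{l:model}.

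\smallskip\noindent
\textbf{Third step: a surface missing $T$.}
By (a) and (c), points of $\M$ with $|u|\leq\pi$ satisfy $q_{-2}<x<q_2$. So each point of $\hat c_1([-N',N'])$ with $|u|\leq\pi$ lies in exactly one of $E_0(q)$ and $E_1(q)$. Call it \emph{even} or \emph{odd} accordingly. On the two added rays, call a point odd if $v>0$ and even if $v<0$. We make two observations.

(i) \emph{At a point of $T$ with $u\in\{-\pi,0,\pi\}$, the number $v\kappa(u)$ is positive if the point is odd, and negative if it is even.}
This is clear on the added rays. Otherwise let $u=j\pi$. The whole orbit $(q_j,q_{j+1})$ lies in $W(q)$, so $v\neq0$. If $v>0$, then $x<q_j$ and $y>q_{j+1}$. This forces $x\in J_{j-1}$ and $y\in J_{j+1}$, so the parity is that of $j+1$. If $v<0$, then $x,y\in J_j$, and the parity is that of $j$. The claim follows from the signs of $\kappa(0)$ and $\kappa(\pm\pi)$.

In particular parity is locally constant on $T\cap\{|u|\leq\pi\}$.

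(ii) \emph{If an even point $P$ and an odd point $P'$ have the same $(u,v)$, then $p(P)\sin u>p(P')\sin u$.}
By (i), we have $0<|u|<\pi$. The point $P$ has two coordinates in open even intervals, and $P'$ has two in open odd intervals. They share $x$ and $y$. So $x\in J_j$ and $y\in J_{j+1}$ for some $j$, while $z(P)$ lies in the even one of these two intervals and $z(P')$ in the odd one. By (a) and (c), either $j=0$ and $0<u<\pi$, or $j=-1$ and $-\pi<u<0$. In the first case $z(P)<z(P')$, so $p(P)>p(P')$. In the second case $p(P)<p(P')$. This proves (ii).

We now look for a function $k(u,v)$ such that $v\kappa(u)+k-p\sin u$ is positive at all odd points and negative at all even points. This condition is convex in $k$, and $T$ projects properly to the $(u,v)$-plane. By (ii), a suitable constant works near each point of the strip $\{|u|\leq\pi\}$. By (i), the constant $0$ works near the three lines $u\in\{-\pi,0,\pi\}$, and also outside a compact set. A partition of unity gives such a function $k$, with compact support in $\{0<|u|<\pi\}$. Then $T$ misses $\Sigma_k$, contradicting Lemma~\ref{l:model}.
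\end{proof}

\section{Consequences for lengths and entropy}\label{s:cons}

It remains to count walls. A fundamental domain of $L_m$ provides a number of them proportional to the period of $\alpha_m$, and a short arc meets only boundedly many.

\begin{proof}[Proof of Theorem~\ref{t:length}]
For $P\in\M$, consider the nonempty open subset of $\orb$
\[ U(P)=\big(z(\phi^1P),z(P)\big)\times\big(y(P),\tau x(P)\big). \]
It contains a lift of a periodic orbit, and the condition $q\in U(P)$ is open in $P$. By compactness of $M$, there are finitely many periodic orbits whose set of lifts $\mathcal D\subset\orb$ meets every $U(P)$. The set $\mathcal D$ is closed, discrete and $\Gamma$-invariant. By Lemma~\ref{l:compact} and cocompactness, there is $N_0$ such that every unit ball of $\M$ meets at most $N_0$ of the walls $W(q)$, $q\in\mathcal D$.

Let $m$ be even and $P\in\tilde\alpha_m$. The sets $U(\phi^iP)$, for $0\leq i<\lfloor l(\alpha_m)\rfloor$, lie in $L_m$. They are pairwise disjoint modulo $\langle g\rangle$, because $g$ translates $\tilde\alpha_m$ by time $\pm l(\alpha_m)$. So $\mathcal D\cap L_m$ contains at least $\lfloor l(\alpha_m)\rfloor$ orbits of $\langle g\rangle$.

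Let $c$ be a smooth transverse $g$-line isotopic to $\mathcal T_m$. By Proposition~\ref{p:wall}, each of these orbits contains a point whose wall meets the arc $c([0,1])$. If this arc has length $\ell$, it is covered by at most $\ell+1$ unit balls. Therefore
\begin{equation}\label{e:count}
\lfloor l(\alpha_m)\rfloor\leq N_0(\ell+1).
\end{equation}

Finally, choose a generic smooth line in $\mathcal T_0$. It projects to an embedded transverse knot $K$. A transverse isotopy starting at $f^n(K)$ lifts to an isotopy of $g$-lines, and by Proposition~\ref{p:shift} these lines are isotopic to $\mathcal T_{2n}$. The theorem follows from \eqref{e:count}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:entropy}]
Let $K$ be given by Theorem~\ref{t:length} for any string. For $i\geq0$, the knot $F^i(K)$ is transversely isotopic to $f^{ni}(K)$. By Proposition~\ref{p:BF}(2), its length is at least $Be^{\delta_0|n|i}/C-C$. Yomdin's theorem \cite{Yo} states that the entropy of a $C^\infty$ map is at least the exponential growth rate of the length of the iterates of any smooth curve.
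\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:order}]
Take a string of pairwise distinct orbits, so that $l(\alpha_j)\to\infty$ as $|j|\to\infty$. If $f^n$ were contact isotopic to the identity for some $n\neq0$, then $K$ would be transversely isotopic to all the $f^{ni}(K)$. This contradicts Theorem~\ref{t:length}.

Now let $M$ be hyperbolic. Choose representatives of finitely many generators and their inverses, with a common Lipschitz constant $\Lambda_0$. If the class of $f^n$ has word length $d$, it has a $\Lambda_0^d$-Lipschitz representative. Hence $\Lambda_0^d\,\mathrm{length}(K)\geq Be^{\delta_0|n|}/C-C$, and $d$ grows linearly in $|n|$.
\end{proof}

\section{Anosov flows tangent to a Reeb Anosov contact structure}\label{s:reeb}

We now prove Theorem~\ref{t:reeb}. The Reeb flow $\phi$ is skew \cite{Ba01}, and we keep the notation $\Lambda,\tau,\Theta$ for it. Let $\orb'$ be the orbit space of $\psi$. Let $\omega_x',\omega_y'$ be forms for $\psi$ as in Section~\ref{ss:contact}, with rates $r_x'>0>r_y'$.

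Let $\mathcal P(\phi)$ and $\mathcal P(\psi)$ be the sets of elements of $\Gamma$ with a fixed point in $\orb$ and $\orb'$ respectively. By \cite[Theorem 1.1]{BFM}, two Anosov flows with the same set $\mathcal P$ are isotopically equivalent, provided that one is transitive and one has no tree of scalloped regions. A skew flow satisfies both conditions. So it suffices to prove that $\mathcal P(\phi)=\mathcal P(\psi)$.

Let $R$ be the Reeb field of $\theta=\omega_x'\mp\omega_y'$. Using $\mu\wedge d\theta=\mu(R)\,\theta\wedge d\theta$, one finds, as in \cite{Ho},
\begin{equation}\label{e:reeb}
\omega_x'(R)=\frac{-r_y'}{r_x'-r_y'}>0,\qquad\mp\,\omega_y'(R)=\frac{r_x'}{r_x'-r_y'}>0.
\end{equation}
These inequalities persist when $\theta$ is replaced by a smooth nondegenerate form that is $C^1$-close to it.

\subsection{Invariant transversals}

\begin{lemma}\label{l:axis}
Let $c\subset\orb'$ be a line positively transverse to the stable foliation, and suppose that $g\in\Gamma$ translates $c$.
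\begin{enumerate}
\item If $g$ translates another positively transverse line in the opposite direction, then $g\in\mathcal P(\psi)$.
\item If $g\in\mathcal P(\psi)$, then some $g$-invariant unstable leaf meets all the stable leaves that meet $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U$ be the union of the stable leaves meeting $c$. Its complement is a disjoint union of closed half-planes, each bounded by a stable leaf, and $g$ permutes them.

In case (1) the second line misses $U$, since otherwise $g$ would send some leaf to both of its sides. In case (2) a fixed point of $g$ lies outside $U$. In both cases $g$ preserves one of the half-planes. It therefore fixes the boundary leaf, and a point $o$ on that leaf. This proves (1).

The unstable leaf of $o$ meets some stable leaf in $U$. So it meets all the images of that leaf under $\langle g\rangle$, and all the leaves separating them. This proves (2).
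\end{proof}

\begin{proposition}\label{p:incl}
We have $\mathcal P(\phi)\subset\mathcal P(\psi)$.
\end{proposition}

\begin{proof}
Let $g$ generate the stabilizer of a string of $\phi$. Both $g$ and $g^{-1}$ are represented by periodic orbits of $\phi$.

We use the following fact: cylindrical contact homology, in each free homotopy class, is the same for all nondegenerate contact forms without contractible Reeb orbits that define isotopic contact structures \cite{BH,HN}. All orbits of $\phi$ are positive hyperbolic, so they have even degree and the differential vanishes (compare \cite{BM}). The homology is thus nonzero in the classes of $g$ and $g^{-1}$.

The same contact structure is defined, up to isotopy, by a nondegenerate form whose Reeb field $R$ satisfies \eqref{e:reeb}. Closed orbits of $R$ are transverse to the stable foliation of $\psi$, so they are not contractible. Hence $R$ has closed orbits in both classes. Their lifts project to two positively transverse lines in $\orb'$, which $g$ translates in opposite directions. Lemma~\ref{l:axis}(1) concludes.
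\end{proof}

\subsection{Semigroups acting on the leaf space}

\begin{lemma}\label{l:semi}
Let $S\subset\Gamma$ be a semigroup containing an element $a$ that moves every point of $\Lambda$ up, and an element $b$ that moves every point down. Then some element of $S$ has a fixed point in $\Lambda$.
\end{lemma}

\begin{proof}
We may assume that $1\notin S$. Since $a$ and $b$ commute with $\tau$, we can choose $n_k\to\infty$ so that the images of a base point under $\sigma_k=a^kb^{n_k}$ are bounded. After extraction the $n_k$ increase. The $\sigma_k$ are then distinct, because $1\notin S$.

We first run the usual argument for convergence groups. Fix $(x,z,y)\in\Theta$. Its images under $\sigma_k^{-1}$ have bounded coordinates and leave every compact subset of $\Theta$. So, after extraction, two consecutive terms $t<t'$ of $(x,z,y,\tau x)$ have $\sigma_k^{-1}t$ and $\sigma_k^{-1}t'$ converging to one point $\zeta$.

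Fix $t''\in(t,t')$ and $\zeta<s<s'<\tau\zeta$. For large $k$ the triples $(\sigma_k^{-1}t'',s,s')$ stay in a compact subset of $\Theta$, and
\[ t''<t'\leq\sigma_ks<\sigma_ks'\leq\tau t<\tau t''. \]
By proper discontinuity, $\sigma_ks'-\sigma_ks\to0$. After extraction, $\sigma_k$ therefore converges to a constant $\zeta'$, uniformly on compact subsets of $(\zeta,\tau\zeta)$.

Let $Y$ be the $\tau$-orbit of $\zeta$. If $S$ preserves $Y$, then $a\zeta=\tau^i\zeta$ and $b\zeta=\tau^{-j}\zeta$ with $i,j>0$, and $a^jb^i$ fixes $\zeta$.

Otherwise, choose $\gamma\in S$ with $\gamma\zeta\notin Y$. For each $n$, at least one of $a^n$ and $\gamma a^n$ sends $\zeta'$ outside $Y$, and the same holds for $b$. Taking $n$ large, we find $\gamma_\pm\in S$ and $i,j>0$ with
\[ \gamma_+\zeta'\in\tau^i(\zeta,\tau\zeta),\qquad\gamma_-\zeta'\in\tau^{-j}(\zeta,\tau\zeta). \]
Let $I$ be a small compact interval around $\zeta'$. For large $k$ we have $\sigma_k\gamma_+I\subset\tau^iI$ and $\sigma_k\gamma_-I\subset\tau^{-j}I$. Then $(\sigma_k\gamma_+)^j(\sigma_k\gamma_-)^i$ maps $I$ into itself.
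\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:reeb}]
By Proposition~\ref{p:incl}, it remains to show that $\mathcal P(\psi)\subset\mathcal P(\phi)$.

The plane $\orb'$ contains a lozenge. Otherwise $\psi$ would be orbit equivalent to a suspension \cite{Ba95,Fe98}. Then $\Gamma$ would be solvable, and $\phi$ would be a suspension too \cite{Pl}. Let $o_0,o_1$ be the corners of a lozenge.

Call a piecewise $C^1$ curve, in $M$, $\M$ or $\orb'$, \emph{increasing} if it is positively transverse to both foliations of $\psi$. Write $o\ll o'$ if an increasing curve in $\orb'$ goes from $o$ to $o'$. Changing the signs of $\omega_x'$ and $\omega_y'$ if needed, we have $o_0\ll o_1$.

Any two points of $M$ are joined by an increasing curve. To see this, let $U$ be the open set of points that can be reached from a given one. By \eqref{e:reeb}, there is a volume preserving flow $R^t$ with increasing orbits. It satisfies $R^1(\overline U)\subset U$. The open set $U\smallsetminus R^1(\overline U)$ then has zero volume, so it is empty. Thus $U$ is closed, and $U=M$.

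Let $\gamma\in\mathcal P(\psi)$ fix $o\in\orb'$, and define
\[ S=\{g\in\Gamma\mid o\ll\sigma o_0\text{ and }\sigma o_1\ll go\text{ for some }\sigma\in\Gamma\}. \]
This is a semigroup, it is nonempty by the previous paragraph, and $\gamma^{\pm1}S=S$.

We claim that $S\cap\mathcal P(\psi)=\emptyset$. An element $g\in S$ translates an increasing line $c$ through $\sigma o_0$ and $\sigma o_1$. If $g\in\mathcal P(\psi)$, Lemma~\ref{l:axis}(2) gives a $g$-invariant unstable leaf that meets the stable leaves of both these corners. Such a leaf passes through the lozenge and separates its corners, so it meets $c$. By invariance it meets $c$ more than once, which is impossible for a transversal. This proves the claim.

By Proposition~\ref{p:incl}, no element of $S$ has a fixed point in $\Lambda$. Suppose that $\gamma\notin\mathcal P(\phi)$, so that $\gamma$ has no fixed point in $\Lambda$, and take $g\in S$. For large $n$, one of $\gamma^{n}g$ and $\gamma^{-n}g$ moves every point of $\Lambda$ up, and the other moves every point down. Both belong to $S$, which contradicts Lemma~\ref{l:semi}.
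\end{proof}

\end{document}
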